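# The Horseshoe Locus for Shift-like Maps in Dimension Three and Higher

Claude

*Autonomous unpublished manuscript*

0. Introduction
1. Quadratic Recurrences; The Normal Form
2. Codings of Solutions
3. Marked Solutions
4. Complex Boxes
5. The First Bifurcation
6. Entropy
7. Lattices

**0. Introduction.** The Hénon map $(x,y)\mapsto(y,\,y^2-A-\delta x)$ is a hyperbolic horseshoe when $A$ is large [DN], and the way this horseshoe is lost as $A$ decreases is now well understood. Bedford and Smillie showed that it is lost through a quadratic tangency [BS1], and they located the tangency for small Jacobian [BS2], [BS3] (see also [CLR], and the numerical study [SDM]). Arai and Ishii [AI] gave a computer-assisted proof that, for every Jacobian, the horseshoe locus and the maximal entropy locus are bounded by the same real analytic graph. In dimension three and higher, the results known to us give only sufficient conditions for a horseshoe (see, for instance, [MS], [FKLS], [LFS]). In this paper we find the exact boundary for a family of quadratic automorphisms in each dimension $k\ge3$.

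Let us recall what happens for $P(s)=s^2-a$. The bounded orbits of $P$ are all real precisely when $a\ge2$, and one orbit decides the matter. This is the orbit $s\mapsto-\beta\mapsto\beta\mapsto\cdots$ which falls onto the larger fixed point $\beta$. Its signs are $?,-,+,+,\dots$, and there are two, one or no real orbits of this kind according as $a>2$, $a=2$ or $a<2$.

We will work with the shift-like maps of Bedford and Pambuccian [BP],
$$f(z_1,\dots,z_k)=(z_2,\dots,z_k,\ z_{k-\nu+1}^2-A-\delta z_1),\qquad 1\le\nu\le k-1 .$$
If $j=\gcd(\nu,k)>1$, then $f^j$ is a product of maps of the same form in lower dimension, so we assume $\gcd(\nu,k)=1$. Let $K\subset\mathbf C^k$ be the set of points with bounded orbits. The *real entropy* of $f$ is its topological entropy on $K\cap\mathbf R^k$. An orbit is the same thing as a sequence satisfying
$$X_{n+\nu}+\delta X_{n+\nu-k}=X_n^2-A,\qquad n\in\mathbf Z.\tag{0.1}$$
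We say that a bounded real solution of (0.1) is *marked* if
$$X_\nu<0,\qquad X_{\nu-k}<0,\qquad X_n\ge0\ \text{ for } n\notin\{0,\nu,\nu-k\}.$$

**Theorem 1.** *Let $k\ge3$ and $\gcd(\nu,k)=1$. There is a real analytic function $A^*$ on $(0,\infty)$, with $\frac74\le A^*(\delta)/(1+\delta)^2<2$, such that for every $\delta>0$:*

*(i) If $A>A^*(\delta)$, there are exactly two marked solutions. The set $K$ is real and hyperbolic, and $f|K$ is conjugate to the full 2-shift.*

*(ii) If $A=A^*(\delta)$, there is exactly one marked solution. The set $K$ is real and the real entropy is $\log2$, but $K$ is not hyperbolic.*

*(iii) If $A<A^*(\delta)$, there is no marked solution. The map $f$ has a non-real periodic point, and the real entropy is less than $\log2$.*

Thus, in the half plane $\delta>0$, the horseshoe locus is connected and simply connected, and its closure is the maximal entropy locus. To describe the maps on the boundary, let $\sigma^\pm\in\{+,-\}^{\mathbf Z}$ be the two sequences which have $\pm$ at position $0$, have $-$ at positions $\nu$ and $\nu-k$, and have $+$ elsewhere.

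**Theorem 2.** *In case (ii), the marked solution is homoclinic to a saddle fixed point. Along it, the tangent spaces of the stable and unstable manifolds meet in a line. The tangency is quadratic and unfolds generically with $A$. No other orbit in $K$ carries a nonzero tangent vector with bounded orbit. Further, $f|K$ is conjugate to the quotient of the full 2-shift obtained by identifying each translate of $\sigma^+$ with the corresponding translate of $\sigma^-$.*

The same method applies to the lattice equation
$$x_n^2=a+\frac1{2d}\sum_{|j|=1}x_{n+j},\qquad n\in\mathbf Z^d,\tag{0.2}$$
which for $d=2$ describes an infinite chain of coupled area-preserving Hénon maps.

**Theorem 3.** *For each $d\ge2$ there is a number $a_d\in(\frac54,2]$ with the following properties. If $a<a_d$, then (0.2) has a non-real periodic solution. If $a\ge a_d$, all bounded complex solutions are real. For $a>a_d$ they form a copy of the full 2-shift over $\mathbf Z^d$, and the linearized equation is uniformly invertible on $\ell^\infty$. For $a=a_d$ they form the quotient of this shift in which one pair of configurations, and each translate of this pair, is identified.*

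We do not treat $\delta<0$; our proof needs the two coefficients on the left side of (0.1) to have the same sign.

The planar counterparts of Theorems 1 and 2 are in [BS3] and [AI]. Their proofs use the topology of the plane to order the pieces of stable and unstable curves. In place of this ordering we use an algebraic identity. In one variable it says that every bounded orbit of $P$ satisfies
$$z_0^2=\tfrac23(a-2)+\tfrac14(z_1+2)^2+\sum_{j\ge2}4^{-j}(z_j-2)^2 .$$
The weights have sum $\frac13<1$, so solving for $z_0$ gives a contraction whenever $a\ge2$. Contractions on sequence space are familiar from the anti-integrable limit [AA], [SM], but there one takes the square root in the recurrence itself, and the estimates fail before the bifurcation is reached.

We will show that a marked solution gives an identity of this kind for (0.1). For the converse, we produce a marked solution from the degree of a system of complex boxes. These boxes are a form of the crossed mappings of [HO], whose degrees were used to detect real orbits in [BS2] and [BS3]. No computer assistance is needed.

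**1. Quadratic Recurrences; The Normal Form.** Let $\Gamma=\mathbf Z^d$, $d\ge1$. Let $S\subset\Gamma-\{0\}$ be a finite set which generates $\Gamma$ as a semigroup, and let $b_j$, $j\in S$, be positive numbers with sum 1. For $a\in\mathbf R$ and $z\in\ell^\infty(\Gamma,\mathbf C)$ we set
$$(Bz)_n=\sum_{j\in S}b_jz_{n+j},\qquad Q^a(z)_n=z_n^2-a-(Bz)_n .$$
A *solution* for $a$ is a bounded sequence with $Q^a(z)=0$. We write $\|z\|$ for the supremum norm and $z^{(n)}$ for the translate $(z_{n+j})_j$.

A solution satisfies $\|z\|^2\le|a|+\|z\|$, so the set $K_a$ of solutions is compact in the product topology. If $a\ge0$, then $\|z\|\le\beta$, where $\beta$ is the larger root of $\beta^2=a+\beta$. We say that $a$ is *totally real* if all periodic solutions are real.

**Lemma 1.1.** *The set of totally real parameters is closed and contains $[2,\infty)$.*

*Proof.* The solutions invariant under $N\Gamma$ are the common zeros of $N^d$ quadrics which do not meet at infinity. There are $2^{N^d}$ of them, counted with multiplicity, and they vary continuously with $a$. This gives the first assertion.

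If $a>2$, then $a>\beta$. For each periodic choice of signs, the map $z\mapsto(\pm\sqrt{a+(Bz)_n})_n$ has a fixed point in $[-\beta,\beta]^{\Gamma/N\Gamma}$. These $2^{N^d}$ real solutions are distinct, so there are no others. $\square$

Let $x$ be a real solution. A summable sequence $(m_n)_{n\ne0}$ is *adjoint* to $x$ if, with the convention $m_0=-1$,
$$2x_nm_n=\sum_{j\in S}b_jm_{n-j}\qquad\text{for all } n\ne0.\tag{1.1}$$
We say that $x$ is *extremal* if it has an adjoint sequence with
$$m_n>0\ \text{ for all } n\ne0,\qquad M:=\sum_{n\ne0}m_n<1 .$$
In this case we write $|y|_m^2=\sum_{j\ne0}m_j|y_j|^2$, so that $|y|_m\le\sqrt M\,\|y\|$.

**Proposition 1.2.** *Let $x$ be an extremal solution for $a_0$, and set*
$$\lambda=2x_0+\sum_{j\in S}b_jm_{-j},\qquad t=x_0-\frac\lambda2,\qquad \kappa=\kappa(a)=(1-M)(a-a_0)+\frac{\lambda^2}4,$$
$$F(z)_n=(z_n-t)^2-\kappa-\sum_{j\ne0}m_j(z_{n+j}-x_j)^2 .$$
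*Then $F=E\circ Q^a$ for every $a$, where $E$ is the invertible operator on $\ell^\infty$ given by $(Ey)_n=y_n-\sum_{j\ne0}m_jy_{n+j}$. In particular, the solutions for $a$ are the zeros of $F$.*

*Proof.* The operator $E$ is invertible because $M<1$. By translation invariance it is enough to compare the zero-th components. With $u=z-x$ we have
$$Q^a(z)_n=2x_nu_n-(Bu)_n+u_n^2-(a-a_0).$$
Multiply by $-m_n$ and sum over all $n\in\Gamma$. By (1.1), the linear terms cancel except for $\lambda u_0$. We are left with
$$\lambda u_0+u_0^2-\sum_{j\ne0}m_ju_j^2-(1-M)(a-a_0),$$
and completing the square gives $F(z)_0$. $\square$

We will construct adjoint sequences as follows. Suppose that $x_n<0$ for $n\in S$ and that $x_n>0$ for $n\notin S\cup\{0\}$. Then (1.1) may be written as $m=e+Tm$ on $\Gamma-\{0\}$, where
$$e_n=\frac{b_n}{2|x_n|}\ \ (n\in S),\qquad e_n=0\ \ (n\notin S),\qquad (Tm)_n=\frac1{2x_n}\sum_{j\in S,\ j\ne n}b_jm_{n-j}.\tag{1.2}$$

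**Lemma 1.3.** *Suppose that $T$ has norm less than 1 on a weighted $\ell^1$ space, and that $m=(I-T)^{-1}e$ is positive on $S$. Then $m_n>0$ for all $n\ne0$.*

*Proof.* Let $W=\Gamma-(S\cup\{0\})$. The restriction $m'=m|W$ satisfies $m'=e'+T'm'$. Here $e'\ge0$ comes from the values of $m$ on $S$, and $T'$ has nonnegative entries and norm less than 1. Thus $m'\ge0$.

It follows from (1.1) that $m_n>0$ whenever $n\in W$ and $m_{n-j}>0$ for some $j\in S$. Now join $0$ to $n\in W$ by a path with steps in $S$. The last visit of this path to $S\cup\{0\}$ is a visit to $S$, and positivity propagates from there. $\square$

**2. Codings of Solutions.** In this section we keep the hypotheses and notation of Proposition 1.2, and we write $\Sigma=\{+,-\}^\Gamma$.

**Theorem 2.1.** *Suppose that $\kappa(a)\ge0$. Then every solution is real. For each $\sigma\in\Sigma$ there is exactly one solution $z^\sigma$ with $\sigma_n(z_n-t)\ge0$ for all $n$. The map $\sigma\mapsto z^\sigma$ is a continuous surjection $\Sigma\to K_a$ which commutes with translations. For fixed $\sigma$, the solution $z^\sigma$ depends continuously on $a$ in the supremum norm.*

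*Proof.* The function $W\mapsto\frac12(|W|-\operatorname{Re}W)$ is subadditive and positively homogeneous. It vanishes at $\kappa$, and its value at $w^2$ is $(\operatorname{Im}w)^2$. Applying it to the equation $F(z)_n=0$, we find
$$(\operatorname{Im}z_n)^2\le\sum_{j\ne0}m_j(\operatorname{Im}z_{n+j})^2\le M\|\operatorname{Im}z\|^2 .$$
Thus $z$ is real.

The solutions with $\sigma_n(z_n-t)\ge0$ are now the fixed points of
$$\Phi_\sigma(z)_n=t+\sigma_n\sqrt{\kappa+|z^{(n)}-x|_m^2}$$
on $\ell^\infty(\Gamma,\mathbf R)$. The square root is a Euclidean norm. By the triangle inequality, $\Phi_\sigma$ has Lipschitz constant $\sqrt M$ in $z$ and Lipschitz constant 1 in $\sqrt\kappa$. This gives existence, uniqueness, and continuity in $a$. Finally, the map $\sigma\mapsto z^\sigma$ has closed graph in the compact space $\Sigma\times K_a$, so it is continuous. $\square$

If $z$ is a solution and $z_n\ne t$, then
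$$(DF(z)u)_n=2(z_n-t)\big(u_n-(Lu)_n\big),\qquad (Lu)_n=\sum_{j\ne0}m_j\frac{z_{n+j}-x_j}{z_n-t}\,u_{n+j}.\tag{2.1}$$
When $\kappa\ge0$ we have $|z^{(n)}-x|_m\le|z_n-t|$, so the Cauchy–Schwarz inequality gives
$$|(Lu)_n|\le\sqrt M\,\|u\|.\tag{2.2}$$
If $\kappa>0$, then $|z_n-t|\ge\sqrt\kappa$ for all $n$. Thus we have:

**Corollary 2.2.** *If $\kappa(a)>0$, then $\sigma\mapsto z^\sigma$ is a homeomorphism. The operators $DQ^a(z)$, $z\in K_a$, are invertible on $\ell^\infty$, and their inverses are uniformly bounded.*

Now we consider the degenerate case.

**Theorem 2.3.** *Suppose that $\lambda=0$, $a=a_0$, and $\inf_{n\ne0}|x_n-t|>0$. Then:*

*(i) Each translate of $x$ has exactly two codes, and every other solution has one. The two codes of $x$ differ only at position $0$.*

*(ii) The kernel of $DQ^a(z)$ in $\ell^\infty$ has dimension 1 if $z$ is a translate of $x$, and it is trivial for every other solution.*

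*(iii) For $a$ near $a_0$, the solutions near $x$ in $\ell^\infty$ correspond, via $\zeta=z_0-t$, to the zeros of an analytic function $\varphi(\zeta,a)$. At $(0,a_0)$ we have $\varphi=\varphi_\zeta=0$, $\varphi_{\zeta\zeta}>0$ and $\varphi_a<0$.*

*Proof.* Here $\kappa=0$ and $t=x_0$. Since all $m_j$ are positive, a solution has $z_n=t$ if and only if $z^{(n)}=x$. This proves (i).

If $z$ is not a translate of $x$, then (2.1) and (2.2) apply at every $n$, so the kernel is trivial. For $z=x$ they apply at every $n\ne0$, and the zero-th row of $DF(x)$ vanishes. Thus each value of $u_0$ determines a unique element $u$ of the kernel, and $\|u\|=|u_0|$. This proves (ii).

By (2.1), (2.2) and the implicit function theorem, the equations $F(z)_n=0$, $n\ne0$, determine $z$ near $x$ as an analytic function of $(\zeta,a)$. The remaining equation is
$$\varphi(\zeta,a):=\zeta^2-(1-M)(a-a_0)-\sum_{j\ne0}m_j(z_j-x_j)^2=0 .$$
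At $(0,a_0)$, the derivative $u=\partial z/\partial\zeta$ is the element of the kernel with $u_0=1$. Thus $\varphi_{\zeta\zeta}=2(1-|u|_m^2)\ge2(1-M)$, and $\varphi_a=-(1-M)$. $\square$

**3. Marked Solutions.** We return to (0.1). Setting $X=(1+\delta)x$ and $A=(1+\delta)^2a$, and reversing the index $n$ if $\delta>1$, we obtain
$$x_n^2=a+b\,x_{n+p}+c\,x_{n+q},\qquad b\ge c>0,\quad b+c=1.\tag{3.1}$$
Here $p>0>q$ are relatively prime and $p-q=k$. This is the recurrence of §1 with $S=\{p,q\}$. A real solution is marked if $x_p,x_q<0$ and $x_n\ge0$ for $n\notin\{0,p,q\}$.

We call $n+p$ and $n+q$ the *successors* of $n$. The *level* of $n$ is the class $i\in\mathbf Z/k$ with $n\equiv ip \pmod k$. Since $p\equiv q\pmod k$, both successors of an index of level $i$ have level $i+1$.

The indices $p$ and $q$ have level 1. They are the successors of $0$. Apart from this, they occur as successors only in $p=k+q$ and $q=-k+p$. The index $-k$ will need special care, because $x_{-k}$ can be small when $c$ is small.

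**Lemma 3.1.** *Let $P(s)=s^2-a$. If $a<\frac74$, then the polynomial $(P^3(s)-s)/(P(s)-s)$ is positive on $\mathbf R$.*

*Proof.* With $v=s^2+s-a$, this polynomial equals $\big((s-\frac12)v-1\big)^2+(\frac74-a)v^2$. $\square$

**Lemma 3.2.** *Let $\frac74\le a\le2$. Suppose there is a real solution with $x_p,x_q\le-1.65$, $x_{p+q}\ge1$, and $x_{jp}\ge1$ for all $j\ge2$. Then $a\ge b\beta$.*

*Proof.* We have $1.9<\beta\le2$. The numbers $\xi_n=\beta-x_n$ lie in $[0,4]$ and satisfy
$$(\beta+x_n)\,\xi_n=\beta^2-x_n^2=b\,\xi_{n+p}+c\,\xi_{n+q}.\tag{3.2}$$
Let $\eta=\sup_{j\ge2}\xi_{jp}$. Then $(\beta+1)\eta\le\eta+4c$, so $\eta\le2.2c$. Since $\xi_{p+q}\le1$, equation (3.2) at $n=p$ gives $\beta^2-x_p^2\le3.2c$. As $\beta+|x_p|>3.5$, we have $|x_p|\ge\beta-c$. Thus
$$a=x_0^2+b|x_p|+c|x_q|\ge b(\beta-c)+1.65c\ge b\beta.\qquad\square$$

**Lemma 3.3.** *Let $x$ be a marked solution for $a$. Then $a\ge\frac74$, and $|x_n|\ge1.7$ at level 1. If $a\le2$, then also*
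$$x_{-k}\ge1.3\sqrt c,\qquad |x_n|\ge1.18\ \text{ for } n\notin\{0,-k\}.$$

*Proof.* The equation $a=x_0^2+b|x_p|+c|x_q|$ shows that $a>0$. Since $k\ge3$, the values at level 2 are nonnegative, so $|x_n|\ge\sqrt a$ at level 1. Let $s=\min(x_0,0)$. Then $a-s^2\ge\sqrt a$, which gives $a\ge1$ and $|s|<\sqrt a\le a$. Set
$$y=\sqrt{a+s},\qquad y_1=\sqrt{a+y}.$$
If $n$ has level $2,\dots,k-1$, the values at its successors are at least $s$, so $x_n\ge y$. It follows that $|x_n|\ge y_1$ at level 1, and therefore $a-s^2\ge y_1$.

This says that $P(s)\le-y_1<s$. Hence $P^2(s)\ge y$ and $P^3(s)\ge s$. By Lemma 3.1, $a\ge\frac74$.

Next, we have $y^2\ge y_1+s^2+s\ge y_1-\frac14$ and $y_1^2\ge\frac74+y$. Using these two inequalities in turn, we find
$$y_1>1.32,\qquad y>1,\qquad y_1>1.65,\qquad y>1.18,\qquad y_1>1.7 .$$

It remains to consider level 0 when $a\le2$. If $n\ne0,\pm k$, then $x_n^2\ge a$. Further, $x_k^2\ge\frac74-2c+1.7b\ge1.6$. Now Lemma 3.2 applies, and it gives $x_{-k}^2\ge a-b\beta+1.7c\ge1.7c$. $\square$

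**Proposition 3.4.** *If $a\le2$, then every marked solution is extremal.*

*Proof.* Let $\rho=1+\frac1{2c}$, so that $b+c\rho=\frac32$. We use the norm $\|m\|_w=\sum_{n\ne0}w_n|m_n|$, where
$$w_n=1\ \ (n>0),\qquad w_n=\rho\ \ (-k\le n<0),\qquad w_n=\rho^2\ \ (n<-k).$$
Then $w_{n+p}\le w_n$ and $w_{n+q}\le\rho w_n$.

The norm of the operator $T$ in (1.2) is the supremum over $n\ne0$ of
$$\frac1{w_n}\left(\frac{b\,w_{n+p}}{2|x_{n+p}|}+\frac{c\,w_{n+q}}{2|x_{n+q}|}\right),$$
where a term with index $0$ is omitted. We estimate this with Lemma 3.3. If neither successor of $n$ is $-k$, it is at most $1.5/2.36<0.64$. For $n=-k-p$ it is at most
$$\frac1{2.6\,\rho\sqrt c}+\frac c{2.36}=\frac{\sqrt c}{1.3\,(1+2c)}+\frac c{2.36}<0.5 .$$
For $n=-p$ it is at most $\sqrt c/2.6<0.5$. Thus $\|T\|\le0.64$. Since $\|e\|_w\le1.5/3.4$, the adjoint sequence $m=(I-T)^{-1}e$ satisfies $\|m\|_w<1.25$.

The numbers $b/\rho^2$ and $c/\rho$ are both at most $4c^2/(1+2c)^2$. This in turn is at most $c^{3/2}$, because $(1+2c)^2-4\sqrt c=(1-2\sqrt c)^2+4c^2$. It follows that
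$$|m_{-k}|\le\frac{b|m_{-k-p}|+c|m_{-p}|}{2.6\sqrt c}\le\frac{1.25\,c^{3/2}}{2.6\sqrt c}<\frac c2 .$$

Let $M'=\sum_{n\ne0}|m_n|$. We sum the equations $m=e+Tm$ over $n\ne0,-k$ and use $|m_{-k}|<\frac14$. This gives
$$M'\le\frac1{3.4}+\frac{M'}{2.36}+\frac14,$$
so $M'<0.95$. Finally,
$$2|x_p|\,m_p=b-c\,m_k>0,\qquad 2|x_q|\,m_q=c-b\,m_{-k}>0,$$
and Lemma 1.3 shows that all $m_n$, $n\ne0$, are positive. $\square$

**4. Complex Boxes.** In this section we show that a totally real parameter has a marked solution. We begin in the generality of §1. For an interval $I\subset\mathbf R$, let $D(I)\subset\mathbf C$ be the disk with diameter $I$, taken open or closed together with $I$. The following fact is standard in one-dimensional dynamics.

**Lemma 4.1.** *If $0<\alpha<\gamma$, then the principal square root maps $D([\alpha^2,\gamma^2])$ into $D([\alpha,\gamma])$.*

*Proof.* By symmetry it is enough to consider $\zeta$ in the open first quadrant. We have
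$$\arg\frac{\zeta^2-\gamma^2}{\zeta^2-\alpha^2}=\arg\frac{\zeta-\gamma}{\zeta-\alpha}+\arg\frac{\zeta+\gamma}{\zeta+\alpha},$$
and the last term is negative. So if $[\alpha^2,\gamma^2]$ subtends an angle of at least $\pi/2$ at $\zeta^2$, then so does $[\alpha,\gamma]$ at $\zeta$. $\square$

Let $(I_n)_{n\in\Gamma}$ be a family of bounded open intervals which agrees with a periodic family outside a finite set. Put $J_n=a+\sum_jb_j\bar I_{n+j}$. We say that $(I_n)$ is a *box system* for $a$ if for each $n$ one of the following holds:

(a) $I_n=\pm(\alpha,\gamma)$ with $0\le\alpha<\gamma$, and $J_n\subset(\alpha^2,\gamma^2)$;

(b) $I_n=(-r,r)$, and $J_n\subset(-r^2,r^2)$.

**Proposition 4.2.** *If $a$ is totally real and $(I_n)$ is a box system for $a$, then there is a real solution with $x_n\in\bar I_n$ for all $n$.*

*Proof.* Suppose first that the system is invariant under $N\Gamma$. Let $\Omega=\prod_{n\in\Gamma/N\Gamma}D(I_n)$. If $z\in\bar\Omega$, then $a+(Bz)_n\in D(J_n)$. By Lemma 4.1, the equation $\zeta^2=a+(Bz)_n$ has no root on $\partial D(I_n)$. It has one root in $D(I_n)$ in case (a), and two in case (b).

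Fix $z^0\in\Omega$. Since $\Omega$ is convex, the holomorphic maps
$$H_\theta(z)_n=z_n^2-a-\big(B(\theta z+(1-\theta)z^0)\big)_n,\qquad 0\le\theta\le1,$$
have no zeros on $\partial\Omega$. Thus they all have the same number of zeros in $\Omega$, and this number is positive for $\theta=0$. A zero of $H_1$ is a periodic solution, so it is real.

In general, let $N$ be a large multiple of the period, and repeat the finite modification $N\Gamma$-periodically. Every local configuration $(I_n,(I_{n+j})_{j\in S})$ of the new family occurs in the old one, so the new family is again a box system. We take a limit of the resulting solutions as $N\to\infty$. $\square$

Now we return to (3.1).

**Lemma 4.3.** *If $a$ is totally real for (3.1), then $a\ge\frac74$.*

*Proof.* A sequence $x_n$ which depends only on the level of $n$ solves (3.1) exactly when its values form an orbit of $P$. Thus $P^k(s)-s$ has only real zeros. For $k=3$ we apply Lemma 3.1.

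Let $k\ge4$. For a polynomial $\psi$, let $P_*\psi(y)$ be the mean of $\psi$ over $P^{-1}(y)$. This is a polynomial of at most half the degree of $\psi$, and it is the constant $\psi(0)$ if $\deg\psi\le1$. So if $\deg\psi\le14$, then $P_*^k\psi(0)=P_*^3\psi(0)$. That is, $\psi$ has the same mean over the zeros of $P^k$ as over the zeros of $P^3$.

By Newton's identities, the zeros of $P^k(s)$ and of $P^k(s)-s$ have the same power sums up to order $2^k-2\ge14$. We conclude that $\chi^2$ has nonnegative mean over the zeros of $P^3$ for every real polynomial $\chi$ of degree at most 7. This forces these eight zeros to be real. Otherwise we could choose $\chi$ to take the values $\pm i$ at a conjugate pair and to vanish at the others.

The zeros of $P^3$ are $\pm\sqrt{a\pm\sqrt{a\pm\sqrt a}}$, so $a\ge0$ and $a^2\ge a+\sqrt a$. The value $a=0$ is excluded, since $s^{2^k}-s$ has non-real zeros. Thus $(a-1)\sqrt a\ge1$, which gives $a>\frac74$. $\square$

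**Theorem 4.4.** *If $a\le2$ is totally real for (3.1), then there is a marked solution.*

*Proof.* By Lemma 4.3, $\frac74\le a\le2$. Let $\beta<\gamma<2.01$, so that $a+\gamma<\gamma^2$. We set
$$I_0=(-0.74,\,0.74),\qquad I_p=I_q=(-\gamma,\,-1.65).$$
We take $I_n=(1.65,\gamma)$ at the other indices of level 1, and $I_n=(1,\gamma)$ at all remaining indices except $-k$. The interval $I_{-k}$ will be either $(0,\gamma)$ or $(-0.74,0.74)$.

With either choice, the conditions for a box system hold at every $n\ne-k$. Indeed, the right endpoint of $J_n$ is at most $a+\gamma<\gamma^2$. The left endpoint is at least:

- $1.75-0.74>1$ at levels $2,\dots,k-1$;
- $2.75>1.65^2$ at level 1;
- $1.75-2.01c+1.65b>1$ at level 0, for $n\ne0,-k$.

Also $J_0\subset[-0.26,0.35]$, while $0.74^2=0.5476$. At the remaining index we have
$$J_{-k}=[\,a-b\gamma+1.65c,\ \ a-1.65b+c\gamma\,].$$

Suppose that
$$a-b\beta+1.65c>0.\tag{4.1}$$
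Then for $\gamma$ close to $\beta$, the choice $I_{-k}=(0,\gamma)$ gives a box system, and Proposition 4.2 gives a marked solution.

It remains to prove (4.1). Its left side is $(a-\beta)+c(\beta+1.65)$, which exceeds $-0.165+3.56c$. This is positive if $c\ge\frac1{20}$. If $c<\frac1{20}$, then $J_{-k}\subset[-0.26,0.533]$, so the choice $I_{-k}=(-0.74,0.74)$ gives a box system. The real solution it provides satisfies the hypotheses of Lemma 3.2. Thus $a\ge b\beta$, and (4.1) follows. $\square$

**5. The First Bifurcation.** Let $a^*$ be the smallest totally real parameter for (3.1), and put $A^*(\delta)=(1+\delta)^2a^*$. By Lemmas 1.1 and 4.3, $a^*$ exists and lies in $[\frac74,2]$. By Theorem 4.4 there is a marked solution $x$ for $a^*$, and by Proposition 3.4 it is extremal. We apply §§1 and 2 to $x$, with $a_0=a^*$.

**Lemma 5.1.** *We have $\lambda=0$ and $-\frac12<t=x_0<0$. Thus $\kappa(a)=(1-M)(a-a^*)$, and Theorem 2.3 applies to $x$.*

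*Proof.* If $\lambda\ne0$, then $\kappa(a)>0$ for some $a<a^*$. By Theorem 2.1 this $a$ is totally real, which is impossible. So $\lambda=0$, and $x_0=-\frac12(b\,m_{-p}+c\,m_{-q})\in(-\frac12,0)$. Lemma 3.3 now gives $\inf_{n\ne0}|x_n-t|>0$. $\square$

The two codes of $x$ are $\sigma^+$ and $\sigma^-$, with the index reversed if $\delta>1$.

**Proposition 5.2.** *There are two marked solutions if $a>a^*$, one if $a=a^*$, and none if $a<a^*$. Further, $a^*<2$.*

*Proof.* A marked solution for $a<a^*$ would be extremal by Proposition 3.4. Theorem 2.1, applied to its own normal form, would then show that $a$ is totally real. So there is none.

Let $a\ge a^*$. A marked solution $z$ has $z_n\ge0>t$ for $n\notin\{0,p,q\}$, and $z_p,z_q\le-1.7<t$. Thus it is $z^{\sigma^+}$ or $z^{\sigma^-}$. These both equal $x$ when $a=a^*$, and they are distinct when $a>a^*$.

To see that both are marked, fix $\sigma=\sigma^\pm$, and consider the set of $a\ge a^*$ for which $z^\sigma$ is marked. This set contains $a^*$. It is closed, since $z_p^\sigma,z_q^\sigma\le t<0$ for all $a$. It is open, since $z^\sigma$ is continuous in the supremum norm and every marked solution has $\inf_{n\ne0}|z_n|>0$. (For $a\le2$ this is Lemma 3.3; for $a>2$ we have $z_n^2\ge a-\beta>0$.) Thus the set is all of $[a^*,\infty)$.

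Finally, by the Schauder–Tychonoff theorem, the map $z\mapsto(\sigma_n^+\sqrt{2+(Bz)_n})_n$ has a fixed point in $[-2,2]^{\mathbf Z}$. This is a marked solution for $a=2$ with $z_0\ge0$. Since $x_0<0$, we have $a^*\ne2$. $\square$

**Proposition 5.3.** *The function $a^*(\delta)$ is real analytic.*

*Proof.* Fix $\delta_0>0$, together with the corresponding $x$ and $E$, and let the weights of $B$ vary with $\delta$. The reduction in the proof of Theorem 2.3, applied to $E\circ Q^a$, now gives a real analytic function $\varphi(\zeta,a,\delta)$. Since $\varphi_\zeta=0$ and $\varphi_a\varphi_{\zeta\zeta}\ne0$ at the base point, the equations $\varphi=\varphi_\zeta=0$ have an analytic solution $(\zeta(\delta),a(\delta))$ near $\delta_0$.

The corresponding real solution $z$ is uniformly close to $x$, so it is marked. Thus $a(\delta)\ge a^*(\delta)$ by Proposition 5.2. On the other hand, $\partial z/\partial\zeta$ is a nonzero element of the kernel of the linearized equation at $z$. Thus $a(\delta)\le a^*(\delta)$ by Corollary 2.2. $\square$

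*Proof of Theorem 2.* We identify $(f,K)$ with the shift on the bounded solutions. Tangent vectors with bounded orbits then correspond to elements of the kernel of $DQ^a$.

The constant solution $\beta$ gives a fixed point of $f$ with characteristic polynomial $s^k-2(1+\delta)\beta s^{k-\nu}+\delta$. By Rouché's theorem it is a saddle with $\nu$ expanding directions.

For $n\notin\{0,p,q\}$, equation (3.2) gives $0\le\xi_n\le(B\xi)_n/\beta$. Iterating this, we see that $x_n\to\beta$ as $n\to\pm\infty$, so $x$ is homoclinic. Along a homoclinic orbit, the tangent vectors with bounded orbits are those tangent to both the stable and the unstable manifold.

The theorem now follows from Theorem 2.3. Part (iii) says that the tangency is quadratic and unfolds generically. By part (i), the coding induces a continuous bijection from the compact quotient of the shift onto $K$, and this is a homeomorphism. $\square$

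*Proof of Theorem 1.* Propositions 5.2 and 5.3 give the properties of $A^*$ and the number of marked solutions. By Theorem 2.1, $K$ is real when $A\ge A^*$.

If $A>A^*$, then Corollary 2.2 shows that $f|K$ is conjugate to the full shift and that no nonzero tangent vector has a bounded orbit. A compact invariant set with the latter property, in which periodic points are dense, is hyperbolic [Se], [Ma]. This proves (i).

If $A=A^*$, then $K$ is not hyperbolic, by Theorem 2. It is a factor of the full shift by a map which is injective off a countable set, so the entropy is $\log2$. This proves (ii).

If $A<A^*$, there is a non-real periodic point by the definition of $a^*$. The statement about entropy follows from Proposition 6.1 below. $\square$

**6. Entropy.** For Hénon maps the following result is due to Bedford, Lyubich and Smillie [BLS].

**Proposition 6.1.** *If the real entropy of $f$ is at least $\log2$, then $K\subset\mathbf R^k$.*

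*Proof.* Let $g=f^{\nu(k-\nu)}$. By induction on (0.1), the last $\nu$ coordinates of $g$ have leading terms $z_j^{2^{k-\nu}}$, $k-\nu<j\le k$, and the other coordinates have lower degree. Similarly, the terms of highest degree in $g^{-1}$ are nonzero multiples of $z_j^{2^\nu}$, $1\le j\le k-\nu$. So $g$ and $g^{-1}$ have disjoint indeterminacy sets, and $g$ is regular in the sense of Sibony.

We use the following facts from [Si]. There are continuous plurisubharmonic functions $G^\pm\ge0$ which vanish exactly on the sets $K^\pm$ of points with bounded forward or backward orbit. The currents $\mu^+=(dd^cG^+)^\nu$ and $\mu^-=(dd^cG^-)^{k-\nu}$ are supported in $K^+$ and $K^-$, and $\mu=\mu^+\wedge\mu^-$ is an invariant probability measure. By De Thélin [DT], $\mu$ is the unique $g$-invariant measure of maximal entropy $\nu(k-\nu)\log2$.

Entropy is upper semicontinuous in the measure for $C^\infty$ maps [N], so $g|K\cap\mathbf R^k$ has a measure of maximal entropy. Under our hypothesis this measure must be $\mu$. Thus $\mu$ is supported in $\mathbf R^k$.

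Let $G=\max(G^+,G^-)$ and $\omega=dd^cG$. We check that $\omega^k=\mu$. For $\epsilon>0$, put $\omega_1=dd^c\max(G^++\epsilon,G^-)$ and $\omega_2=dd^c\max(G^+,G^-+\epsilon)$. The measure
$$\omega_1^\nu\wedge\omega_2^{k-\nu}-\mu^+\wedge\omega_2^{k-\nu}-\omega_1^\nu\wedge\mu^-+\mu$$
vanishes on each of the open sets $\{G^++\epsilon>G^-\}$ and $\{G^-+\epsilon>G^+\}$, and these cover $\mathbf C^k$. Letting $\epsilon\to0$, we get
$$\omega^k=\mu^+\wedge\omega^{k-\nu}+\omega^\nu\wedge\mu^--\mu .$$
Since $G=G^\mp$ on the support of $\mu^\pm$, the first two terms on the right both equal $\mu$. Thus $\omega^k=\mu$.

Now let $\Omega$ be an open ball containing $K=\{G=0\}$. Choose $\eta>0$ so that the plurisubharmonic function $v(z)=\eta\,|\operatorname{Im}z|$ satisfies $v\le G$ on $\partial\Omega$. We also have $v\le G$ on the support of $(dd^cG)^k$. By the domination principle [BT], these two inequalities imply $v\le G$ throughout $\Omega$. Thus $\operatorname{Im}z=0$ on $K$. $\square$

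**7. Lattices.** We now take $\Gamma=\mathbf Z^d$ with $d\ge2$. We let $S$ be the set of the $2d$ neighbors of $0$, with $b_j=\frac1{2d}$, and we write $W=\Gamma-(S\cup\{0\})$. The neighbors of a point of $S$ are $0$ and $2d-1$ points of $W$. A point of $W$ is not a neighbor of $0$, and at most half of its neighbors lie in $S$.

**Proposition 7.1.** *If $a\le2$ is totally real for (0.2), then $a\ge1.28$, and there is an extremal solution with $x_n\le-1.28$ on $S$ and $x_n\ge0.93$ on $W$.*

*Proof.* The 2-cycle of $P$ gives a periodic solution of (0.2), so $a\ge\frac34$. Thus $\beta\ge\frac32$, and $a-\frac\beta2=\beta(\beta-\frac32)$ is nonnegative and increases with $a$. Let $\gamma=\beta+0.01$, and set
$$I_0=(-1,1),\qquad I_n=(-\gamma,-\sqrt a)\ \ (n\in S),\qquad I_n=(0.4,\gamma)\ \ (n\in W).$$
We have $J_0\subset[-0.76,0.59]$. The left endpoint of $J_n$ is at least $a-\frac14+\frac34(0.4)>a$ for $n\in S$, and at least $a-\frac\gamma2+0.2>0.4^2$ for $n\in W$. All right endpoints are less than $\gamma^2$. So this is a box system, and Proposition 4.2 gives a real solution with $x_n\in\bar I_n$.

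Let $y=\inf_Wx_n$ and $y_1=\min_S|x_n|$. The equation at $0$ gives $a\ge x_0^2+y_1\ge x_0^2+\sqrt a$, so $a\ge1$ and $|x_0|<0.77$. The other equations give
$$y^2\ge a-\frac\beta2+\frac y2,\qquad y_1^2\ge a-\frac{0.77}4+\frac{3y}4 .$$
From $a\ge1$ we get $a-\frac\beta2\ge0.19$, and so $y\ge0.75$. Then $a^2\ge y_1^2\ge a+0.37$, which gives $a\ge1.28$ and $y_1\ge1.28$. Now $a-\frac\beta2\ge0.41$, and so $y\ge0.93$.

In the unweighted $\ell^1$ norm we thus have $\|T\|\le1/1.86$ and $\|e\|_1\le1/2.56$. Hence $m=(I-T)^{-1}e$ satisfies $\sum_{n\ne0}|m_n|<0.85$. For $n\in S$, equation (1.1) reads
$$2|x_n|\,m_n=\frac1{2d}\Big(1-\sum_{j\in S,\ j\ne n}m_{n-j}\Big),$$
so $m_n>0$. By Lemma 1.3, $x$ is extremal. $\square$

*Proof of Theorem 3.* Let $a_d$ be the smallest totally real parameter. By Lemma 1.1 and Proposition 7.1 it exists and lies in $[1.28,2]$. Let $x$ be the extremal solution for $a_d$ given by Proposition 7.1. As in Lemma 5.1, we have $\lambda=0$ and $-\frac12<t<0$, so $\inf_{n\ne0}|x_n-t|>0$. The assertions for $a\ge a_d$ follow from Theorem 2.1, Corollary 2.2 and Theorem 2.3. The assertion for $a<a_d$ is the definition of $a_d$. $\square$
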